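\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\diver}{\operatorname{div}}

\begin{document}

\title{Fractional minimal surfaces of arbitrary genus in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_g$ be the Costa--Hoffman--Meeks surface of genus $g\ge1$. For every $s<1$ close enough to $1$ we construct a connected, properly embedded surface in $\R^3$, of genus $g$ and with three ends, whose fractional mean curvature of order $s$ vanishes. These surfaces converge to $M_g$ on compact sets as $s\to1$. At infinity each of them is asymptotic to the union of a plane and a double cone of slope $(1+o(1))\sqrt{1-s}$.
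\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is devoted to the fractional minimal surface equation
\begin{equation}\label{main_eq}
\mathrm{p.v.}\int_{\R^3}\frac{\mathbf 1_{\R^3\setminus E}(y)-\mathbf 1_E(y)}{|x-y|^{3+s}}\,dy=0\qquad\forall\,x\in\partial E,
\end{equation}
where $s\in(0,1)$ and $E\subset\R^3$ is an open set with $C^2$ boundary. It is the Euler equation of the fractional perimeter, introduced by Caffarelli, Roquejoffre and Savin \cite{CRS}, which describes interfaces between two phases with long range interaction. We call $\partial E$ an \emph{$s$-minimal surface} if \eqref{main_eq} holds; no minimising property is required. After multiplication by $1-s$, the left-hand side tends to a multiple of the mean curvature as $s\to1$. One therefore expects the classical minimal surfaces to have fractional counterparts.

On closed manifolds, $s$-minimal surfaces have been produced by min-max methods \cite{CFS}, and solutions close to a stable minimal surface are constructed in \cite{DDSV}. In the whole space, on the other hand, few examples are known. They include the helicoid \cite{CDP}, the fractional Lawson cones \cite{DPW} and an infinite union of concentric spheres \cite{GNT}. One reason is that the ends of an $s$-minimal surface attract each other, so that they cannot remain close to planar or catenoidal ends (see \cite{CV} for the resulting growth estimate). D\'avila, del Pino and Wei discovered this effect and proved the following.

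\begin{theorem}[\cite{DPW}]\label{th_DPW}
For $s$ close to $1$ there exists a connected embedded $s$-minimal surface of revolution in $\R^3$, which approaches the catenoid on compact sets as $s\to1$. Its two ends grow linearly, with slope $(1+o(1))\sqrt{1-s}$.
\end{theorem}

This surface has genus zero. To our knowledge, it has remained open whether $\R^3$ contains a properly embedded $s$-minimal surface of finite positive genus, for any value of $s$. In the classical theory, the corresponding question was answered by the surfaces $M_g$ of Costa \cite{C} and Hoffman and Meeks \cite{HM}, which have genus $g\ge1$, one planar end and two catenoidal ends. Here we construct their fractional counterparts, for every $g$. We write the points of $\R^3$ as $(x',x_3)$ and we set $r:=|x'|$. The axis of $M_g$ is vertical, and its scale is fixed in Section \ref{sec_CHM}.

\begin{theorem}\label{main_th}
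Let $g\ge1$. There exist $s_g\in(0,1)$ and $R_0>0$ such that, for any $s\in(s_g,1)$, there is a connected, properly embedded $s$-minimal surface $\Sigma_s\subset\R^3$ of class $C^{2,1/4}$ which is diffeomorphic to $M_g$. In particular $\Sigma_s$ has genus $g$ and three ends. Moreover:
\begin{enumerate}
\item[(i)] $\Sigma_s$ has the $g+1$ vertical planes of symmetry of $M_g$, and $\Sigma_s\to M_g$ in $C^2$ on compact sets as $s\to1$.
\item[(ii)] $\Sigma_s\cap\{r>R_0\}$ is the union of the graphs of three functions $U_{-1}<U_0<U_1$, and
$$\lim_{|x'|\to\infty}\frac{U_j(x')}{|x'|}=j\,a_s,\qquad\text{where }\ a_s=(1+o(1))\sqrt{1-s}\ \text{ as }s\to1.$$
\end{enumerate}
\end{theorem}

The stated regularity is the one given by the construction; for higher regularity, which is a local question, we refer to \cite{BFV}. There is no non degeneracy assumption, because the bounded Jacobi fields of $M_g$ are known for every $g$, by Nayatani \cite{N} and Morabito \cite{Mo}. We make no claim for $s$ far from $1$ or for more than three ends.\\

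The proof is a gluing construction. Far from the axis we replace the ends of $M_g$ with a solution to a system of three interacting sheets, and then we correct the resulting surface by a fixed point argument. The profile of the ends comes from \cite{DPW}, and the system for several sheets also appears in \cite{CDSV}. A construction starting from $M_g$ was carried out for the Allen--Cahn equation in \cite{DKW}, but there the interface keeps the ends of the minimal surface.

Since our problem has no rotational symmetry, the one-variable analysis behind Theorem \ref{th_DPW} is not available. Two observations replace it. First, we allow the correction to grow linearly, like the cone itself. In the resulting scale invariant norms the error only has to be $o(\sqrt{1-s})$, so that a crude matching is enough and the cone need not be found in advance. Second, in these norms the linearised operator, which has order $1+s$, is close to the composition of a \emph{local} second order operator with the Bessel potential of order $1-s$. Thus we only need to invert a local operator, and this reduces to the non degeneracy of $M_g$ and to an explicit bound for an ODE.\\

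The paper is organised as follows. In Section \ref{sec_surface} we recall the properties of $M_g$ and we introduce the function spaces. In Section \ref{sec_approx} we construct the approximate solution and we estimate its error. Section \ref{sec_proof} contains the proof of Theorem \ref{main_th}. There we first state two propositions and solve the equation, then we prove these propositions, and finally we identify the cone at infinity.

Throughout the paper
$$\sigma:=1-s,\qquad \ell:=\tfrac12|\log\sigma|,$$
and $\sigma$ is small. The positive constants $c,C$ may depend on $g$ and on the cutoff functions fixed below, but not on $\sigma$.

\section{The underlying minimal surface}\label{sec_surface}

\subsection{The Costa--Hoffman--Meeks surfaces}\label{sec_CHM}

We fix $g\ge1$ and write $M:=M_g$. By \cite{HM}, $M$ is invariant under the group $G$ generated by the reflections in $g+1$ planes through the vertical axis, consecutive planes meeting at the angle $\pi/(g+1)$. We translate and dilate $M$ so that, for a large $R_0$, the set $M\cap\{r\le R_0\}$ is compact and $M\cap\{r>R_0\}$ consists of three \emph{ends}. These are the graphs of functions
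\begin{equation}\label{ends}
v_j(x')=j(\log r+b_0)+O(r^{-1}),\qquad j=-1,0,1,
\end{equation}
where $b_0$ is a constant and the expansion can be differentiated. We choose the unit normal $\nu$ so that $\nu_3$ has the sign $\eps_j:=(-1)^j$ on the $j$-th end.

We fix a smooth $G$-invariant function $\rho\ge1$ on $M$ which equals $r$ on the ends. We also fix a smooth $G$-equivariant vector field $N$ along $M$ such that $N\cdot\nu>0$ everywhere and $N=\eps_je_3$ on the $j$-th end.

\subsection{Function spaces}\label{sec_spaces}

We cover $M$ with finitely many $G$-invariant open sets, which we call \emph{patches}. The first patch is the union of the three ends, each with the coordinates $(\log r,\theta)$, where $\theta$ is the polar angle. We regard functions on an end as functions on a half-plane which are periodic in $\theta$. Every other patch is a union of disjoint small geodesic discs centred at the points of one $G$-orbit, with normal coordinates. Thus, in the coordinates of any patch, $G$ acts by Euclidean isometries.

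A \emph{cutoff} is a smooth $G$-invariant function which is constant for large $r$ and is supported in one patch, at positive distance from its boundary. We fix a partition of unity $\{\chi_i\}$ made of cutoffs, one for each patch, with $\chi_0$ belonging to the first patch.

We denote by $\|\cdot\|_\beta$ the norm of $C^\beta(\R^2)$. This is the H\"older space $C^{k,\beta-k}$ if $k<\beta<k+1$, and the usual space of functions with bounded derivatives if $\beta$ is an integer. On $M$, we let $C^\beta$ be the space of $G$-\emph{invariant} functions with finite norm $\|h\|_\beta:=\sum_i\|\chi_ih\|_\beta$. On an end such functions only contain the frequencies $e^{im\theta}$ with $m\in(g+1)\mathbb Z$. In particular, the frequencies $m=\pm1$ are absent.

We will use the following consequence of the Littlewood--Paley characterisation of H\"older spaces (see \cite[Chapter 2]{BCD}). Let $p(\xi)$ be continuous on $\R^2$ and smooth away from $0$. Assume that $|p(0)|\le A$ and that, for $0\le k\le4$,
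\begin{equation}\label{mult}
|\xi|^k|\nabla^k(p-p(0))|\le A|\xi|^{1/2}\quad\text{if }|\xi|\le2,\qquad|\xi|^k|\nabla^kp|\le A|\xi|^\mu\quad\text{if }|\xi|\ge1.
\end{equation}
Then $\|p(D)h\|_\beta\le CA\|h\|_{\beta+\mu}$, provided $\beta$ and $\beta+\mu$ belong to $(0,3)$ and are at distance at least $1/8$ from the integers.

We set $J^\mu:=(1-\Delta)^{\mu/2}$ on $\R^2$. Applied in the coordinates of a patch, this operator commutes with $G$.

\begin{lemma}\label{lemma_J}
For small $\sigma$,
\begin{gather}
\|J^\sigma h\|_{1/2-\sigma}\le C\|h\|_{1/2},\qquad\|J^{-\sigma}h\|_{1/2}\le C\|h\|_{1/2-\sigma},\label{J1}\\
\|J^{-\sigma}h-h\|_{1/2}\le C\sigma\|h\|_1,\label{J2}\\
\|J^{-\sigma}(ah)-aJ^{-\sigma}h\|_{1/2}\le C\sigma\|a\|_2\|h\|_0.\label{J3}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{J1} follow from \eqref{mult}. So does \eqref{J2}, since $(1+|\xi|^2)^{-\sigma/2}-1$ satisfies \eqref{mult} with $\mu=1/4$ and $A=C\sigma$. The kernel of $J^{-\sigma}$ is
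$$k(z)=\frac1{4\pi\Gamma(\sigma/2)}\int_0^\infty t^{\sigma/2-2}e^{-t-|z|^2/4t}\,dt,$$
hence $|k|+|z||\nabla k|\le C\sigma|z|^{-2}e^{-|z|/2}$. The operator in \eqref{J3} has the kernel $k(x-y)(a(y)-a(x))$. With $z=x-y$, this kernel is bounded by $C\sigma\|a\|_2|z|^{-1}e^{-|z|/2}$, and its gradient in $x$ by $C\sigma\|a\|_2|z|^{-2}e^{-|z|/2}$. This gives \eqref{J3}.
\end{proof}

\subsection{Non degeneracy}

Let $\mathcal J:=\Delta_M+|A_M|^2$ be the Jacobi operator of $M$. The next result was proved in \cite{N} for $g\le37$ and in \cite{Mo} for all other $g$.

\begin{theorem}[\cite{N,Mo}]\label{th_nondeg}
The bounded solutions to $\mathcal Ju=0$ are the linear combinations of $\nu_1,\nu_2,\nu_3$ and $x_1\nu_2-x_2\nu_1$.
\end{theorem}

We also need the Fredholm theory on manifolds with cylindrical ends, in the following standard equivariant form. Only the frequencies allowed by the symmetry matter, because on each end the limit operator is inverted frequency by frequency.

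\begin{proposition}[\cite{LM,MP}]\label{prop_fredholm}
Let $S$ be a Riemannian surface which, outside a compact set, is a finite union of ends $\{(t,\theta)\in(0,\infty)\times S^1\}$, and let $V$ be a smooth function. Assume that on each end the metric tends to $dt^2+d\theta^2$ and $V$ tends to a constant $\kappa$, exponentially and with all derivatives. Let $w>0$ be smooth and equal to $e^t$ or to $e^{-t}$ on each end. Assume that $V$ and $w$ are invariant under a finite group of isometries, and that $m^2-\kappa\ne1$ for each end and each frequency $m$ occurring in invariant functions. Then, on invariant functions and for $\beta\in(0,1)$, the operator
$$\Delta_S+V:\ wC^{2+\beta}(S)\to wC^\beta(S)$$
is Fredholm. It is surjective if there is no invariant solution $u\not\equiv0$ to $\Delta_Su+Vu=0$ with $|u|\le C/w$.
\end{proposition}

In the surjective case, a right inverse chosen for $\beta=1/4$ is bounded uniformly for $\beta\in[1/4,1/2]$, by the local Schauder estimates.

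\begin{lemma}\label{lemma_M}
The operator $\cL_M\phi:=\rho\,\mathcal J(\rho\,\phi\,N\cdot\nu)$ has a right inverse $C^\beta\to C^{2+\beta}$ which is bounded uniformly for $\beta\in[1/4,1/2]$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop_fredholm} to the metric of $M$ multiplied by $\rho^{-2}$, with $V=\rho^2|A_M|^2$, $\kappa=0$ and $w=\rho$. Let $u$ be an invariant Jacobi field with $|u|\le C/\rho$. By Theorem \ref{th_nondeg} it is a combination of four fields, and three of them have zero average over $G$. Hence $u$ is a multiple of $\nu_3$. Since $\nu_3\to\pm1$ along the ends, $u=0$.
\end{proof}

\section{The approximate solution}\label{sec_approx}

\setcounter{equation}{0}

\subsection{The profile of the ends}

Let $f$ be the smooth radial solution to
\begin{equation}\label{profile}
f''+\frac{f'}r=\frac1f,\qquad f(0)=1,\quad f'(0)=0.
\end{equation}
Since $rf'=\int_0^r\tau/f(\tau)\,d\tau$, the function $f$ is increasing and $1\le f\le1+r^2/4$. In particular it is defined for all $r$. The explicit constant in the next lemma is essential for the linear theory.

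\begin{lemma}\label{lemma_profile}
The function $y(t):=e^{-t}f(e^t)$ satisfies $y>5/6$ on $\R$. Moreover, $y\to1$ exponentially as $t\to+\infty$, together with all derivatives.
\end{lemma}

\begin{proof}
Equation \eqref{profile} becomes
$$\ddot y+2\dot y=\frac1y-y.$$
This is a damped motion in the potential $y^2/2-\log y$. The potential is proper on $(0,\infty)$, and its only critical point $y=1$ is a non degenerate minimum. The second statement follows.

Since $f$ is increasing, $f'>r/(2f)=1/(2y)$. As $\dot y=f'-y$, we have $\dot y>-1/2$ whenever $y=1$. Let $(t_0,t_1)$ be a maximal interval on which $z:=1-y>0$. Then $t_0$ is finite, because $y\to\infty$ as $t\to-\infty$. On this interval $1/y-y\ge2z$. Therefore $Z:=e^{t-t_0}z$ satisfies
$$\ddot Z+Z\le0,\qquad Z(t_0)=0,\qquad\dot Z(t_0)<1/2.$$
By variation of constants, $t_1\le t_0+\pi$ and $Z\le\frac12\sin(t-t_0)$ on $(t_0,t_1)$. Hence $z\le\frac12e^{-\pi/4}\sin(\pi/4)<1/6$.
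\end{proof}

We set
$$F(r):=\ell\,f\big(\sqrt\sigma\,r/\ell\big),$$
so that $\Delta F=\sigma/F$ in $\R^2$. By Lemma \ref{lemma_profile}, $F$ is comparable to $\ell+\sqrt\sigma\,r$, and $r^{k-1}|F^{(k)}|\le C_k\sqrt\sigma$ for $k\ge1$. Also $F(r)/r\to\sqrt\sigma$ as $r\to\infty$.

\subsection{An auxiliary surface}

Let $R:=(\ell/\sigma)^{1/2}$, and let $\vartheta$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $r>R_0$ we set
$$u_j:=\vartheta(r/R)\,v_j+\big(1-\vartheta(r/R)\big)\,jF.$$
We define $Y:M\to\R^3$ to be the inclusion on $M\cap\{r\le R_0\}$ and the map $(x',v_j(x'))\mapsto(x',u_j(x'))$ on the $j$-th end. We have $\log R=\ell+\frac12\log\ell$, and $F=\ell+O(1)$ for $r\le2R$. Hence
\begin{equation}\label{matching}
r^k|\nabla^k(u_j-j\ell)|\le C_k\log\ell\qquad\text{for }R\le r\le2R,\quad k\ge0.
\end{equation}
The distance between the sheets, and its ratio to $r$, are measured by
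$$d(x'):=\log r+\sqrt\sigma\,r,\qquad\delta:=d/r\in[\sqrt\sigma,1].$$
Indeed, if $R_0$ is large, then on the ends
\begin{equation}\label{gap}
r^k|\nabla^ku_j|\le C_kd,\qquad u_j(y')-u_i(x')\ge c\,d(x')\quad\text{if }j>i,\ |y'-x'|\le|x'|/2.
\end{equation}

We look for a solution parametrised by
$$Y_\phi:=Y+\rho\,\phi\,N,\qquad\phi\in\cB:=\big\{\phi\in X:\ \|\phi\|_X\le\sqrt\sigma\,\ell^{-1/4}\big\},\qquad X:=C^{5/2-\sigma}.$$
The ends of $Y_\phi(M)$ are the graphs of $U_j:=u_j+\eps_j\,r\,\phi_j$, where $\phi_j$ is the restriction of $\phi$ to the $j$-th end. Since $\sqrt\sigma\,r\le d$, the functions $U_j$ satisfy \eqref{gap} as well, for $k\le2$. In particular the three graphs are disjoint. On a fixed compact part of $M$, the map $Y_\phi$ is $C^2$-close to the inclusion. Therefore $Y_\phi$ is a proper embedding. We denote by $\nu_\phi$ its unit normal, oriented like $\nu$, by $dA_\phi$ its area element, and by $H[Y_\phi]:=\diver\nu_\phi$ its mean curvature.

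\subsection{The local model and its error}

The operator that will replace the fractional mean curvature is
\begin{equation}\label{def_H}
\cH(\phi):=\frac\pi2\,\rho\,H[Y_\phi]+\cK(\phi),
\end{equation}
where $\cK(\phi)=0$ outside the ends and
$$\cK(\phi):=\pi\sigma\,r\,\chi_0\sum_{j\ne i}\frac{\eps_j}{U_j-U_i}\qquad\text{on the $i$-th end.}$$
Thus, on the part of the $i$-th end where $\chi_0=1$,
\begin{equation}\label{H_ends}
\eps_i\cH(\phi)=-\frac\pi2\,r\bigg(\diver\frac{\nabla U_i}{\sqrt{1+|\nabla U_i|^2}}-2\sigma\sum_{j\ne i}\frac{(-1)^{i-j}}{U_j-U_i}\bigg).
\end{equation}
The coefficients of $D\cK(\phi)$ are of size $\sigma r^2/d^2\le1$. By \eqref{gap}, as operators from $X$ to $C^1$,
\begin{equation}\label{DK}
\|D\cK(0)\|\le C,\qquad\|D\cK(\phi)-D\cK(0)\|\le C\sigma^{-1/2}\|\phi\|_X\le C\ell^{-1/4}\qquad\forall\,\phi\in\cB.
\end{equation}

\begin{lemma}\label{lemma_error}
$\|\cH(0)\|_1\le C\sqrt\sigma\,\ell^{-1/3}$.
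\end{lemma}

\begin{proof}
For $r\le2R$ we have $|\cK(0)|\le C\sigma r/\log r\le C(\sigma/\ell)^{1/2}$. The mean curvature of $Y$ vanishes for $r\le R$. For $R\le r\le2R$, \eqref{matching} gives
$$r|H[Y]|\le CR^{-1}\log\ell=C(\sigma/\ell)^{1/2}\log\ell.$$
For $r\ge2R$ we have $u_j=jF$, so that
$$2\sigma\sum_{j\ne i}\frac{(-1)^{i-j}}{u_j-u_i}=\frac{i\sigma}F=\Delta u_i,\qquad i=-1,0,1.$$
Only the nonlinear part of the mean curvature remains in \eqref{H_ends}, and it is bounded by $Cr|\nabla F|^2|\nabla^2F|\le C\sigma^{3/2}$. The same bounds hold after one derivative in the coordinates $(\log r,\theta)$.
\end{proof}

\section{The proof of Theorem \ref{main_th}}\label{sec_proof}

\subsection{A fixed point argument}\label{sec_fixed}

For $\phi\in\cB$ and $x\in M$ we set
\begin{equation}\label{def_N}
\cN(\phi)(x):=\sigma\,\rho(x)^s\int_M\frac{(Y_\phi(y)-Y_\phi(x))\cdot\nu_\phi(y)}{|Y_\phi(y)-Y_\phi(x)|^{3+s}}\,dA_\phi(y).
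\end{equation}
The integral converges absolutely, since the surface is $C^2$ and has quadratic area growth. The connected, properly embedded surface $Y_\phi(M)$ bounds an open set $E$ with outer normal $\nu_\phi$. We have $\diver(z|z|^{-3-s})=-s|z|^{-3-s}$. Hence, by the divergence theorem, the left-hand side of \eqref{main_eq} at $Y_\phi(x)$ equals $2/s$ times the integral in \eqref{def_N}. So we have to solve
$$\cN(\phi)=0,\qquad\phi\in\cB.$$
The next result compares $\cN$ with the local operator $\cH$. We write $\cL:=D\cH(0)$.

\begin{proposition}\label{prop_expansion}
The map $\cN:\cB\to C^{1/2}$ is of class $C^1$, and the following estimates hold.
\begin{enumerate}
\item[(a)] $\|\cN(0)-\cH(0)\|_{1/2}\le C\sigma$.
\item[(b)] $\|(D\cN(\phi)-D\cN(0))\psi\|_{1/2}\le C\ell^{-1/4}\|\psi\|_X$ for any $\phi\in\cB$ and $\psi\in X$.
\item[(c)] If $\zeta$ is a fixed cutoff and $\sigma$ is small, then in the coordinates of its patch
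$$\|\zeta\,D\cN(0)\psi-J^{-\sigma}(\zeta\,\cL\psi)\|_{1/2}\le C\sqrt\sigma\,\|\psi\|_X\qquad\forall\,\psi\in X.$$
\end{enumerate}
\end{proposition}

This will be proved in Section \ref{sec_expansion}. In Section \ref{sec_linear} we deduce the following from (c).

\begin{proposition}\label{prop_inverse}
The operator $D\cN(0)$ has a right inverse $\cQ:C^{1/2}\to X$ with $\|\cQ\|\le C$.
\end{proposition}

By Lemma \ref{lemma_error} and (a), $e:=\|\cN(0)\|_{1/2}\le C\sqrt\sigma\,\ell^{-1/3}$. Therefore $\cQ$ maps the ball $\{\|h\|_{1/2}\le2e\}$ into $\cB$, if $\sigma$ is small. On this ball, the map
$$h\mapsto h-\cN(\cQ h)$$
has the derivative $(D\cN(0)-D\cN(\cQ h))\cQ$, whose norm is at most $C\ell^{-1/4}\le1/2$ by (b). It is thus a contraction of the ball into itself. Its fixed point $h$ gives a solution $\phi=\cQ h$ such that
\begin{equation}\label{size}
\cN(\phi)=0,\qquad\|\phi\|_X\le C\sqrt\sigma\,\ell^{-1/3}.
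\end{equation}
The surface $\Sigma_s:=Y_\phi(M)$ has all the properties stated in Theorem \ref{main_th}, except possibly the limit in (ii). That limit is computed in Section \ref{sec_cone}.

\subsection{The linear problem}\label{sec_linear}

\subsubsection{Three interacting sheets}

We linearise the expression in brackets in \eqref{H_ends} at $U_j=jF$, and we replace the mean curvature with the Laplacian. This gives the operator $\Delta+\sigma F^{-2}\mathsf A$, acting on $\R^3$-valued functions, where
$$(\mathsf A\psi)_i:=2\sum_{j\ne i}\frac{(-1)^{i-j}}{(i-j)^2}(\psi_j-\psi_i),\qquad\text{that is}\qquad\mathsf A=\begin{pmatrix}3/2&-2&1/2\\-2&4&-2\\1/2&-2&3/2\end{pmatrix}.$$
The eigenvalues of $\mathsf A$ are $0,1,6$, with eigenvectors $(1,1,1)$, $(1,0,-1)$, $(1,-2,1)$. We consider
$$\cL_\infty\psi:=r\,(\Delta+\sigma F^{-2}\mathsf A)(r\psi)$$
on $\R^2\setminus\{0\}$, which we identify with the cylinder $\R\times S^1$ through the coordinates $(\log r,\theta)$.

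\begin{lemma}\label{lemma_sheets}
On $G$-invariant functions, $\cL_\infty$ has a right inverse $C^\beta(\R\times S^1)\to C^{2+\beta}(\R\times S^1)$ which is bounded uniformly in $\sigma$ and in $\beta\in[1/4,1/2]$.
\end{lemma}

\begin{proof}
Let $t:=\log(\sqrt\sigma\,r/\ell)$. Then $\sigma r^2F^{-2}=y(t)^{-2}=:q(t)$. After diagonalising $\mathsf A$, we are left with the operators
$$e^{-t}\big(\partial_t^2+\partial_\theta^2+\kappa\,q(t)\big)e^t,\qquad\kappa\in\{0,1,6\},$$
which do not depend on $\sigma$. By Lemma \ref{lemma_profile}, $q$ tends exponentially to $0$ at $-\infty$ and to $1$ at $+\infty$, and $0<q<36/25$. The admissible frequencies satisfy $m^2\ne1$, and $m^2\ne2,7$ for any integer $m$. Hence Proposition \ref{prop_fredholm} applies, with $w=e^t$. It remains to show that, for $m=0$ and for $m\ge2$,
$$\ddot u=(m^2-\kappa q)\,u,\qquad|u|\le Ce^{-t}\ \text{ on }\R\qquad\Longrightarrow\qquad u=0.$$

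Assume first that $m=0$, or that $m=2$ and $\kappa=6$. Then $m^2-\kappa\le0$. As $t\to+\infty$, any nonzero solution is asymptotic to a nonzero affine or trigonometric function, so it does not tend to zero.

In all the other cases $m\ge2$ and $m^2-\kappa q>0$, because $36/25<4$ and $6\cdot36/25<9$. As $t\to-\infty$, the bound $|u|\le Ce^{-t}$ excludes the behaviour $e^{-mt}$. Thus $u$ tends to zero at both ends, and $u=0$ by the maximum principle.
\end{proof}

\subsubsection{The local operator}

\begin{lemma}\label{lemma_local}
The operator $\cL$ has a right inverse $\cG:C^{1/2-\sigma}\to X$ with $\|\cG\|\le C$.
\end{lemma}

\begin{proof}
In this proof $O(\cdot)$ refers to the norm of operators from $X$ to $C^{1/2-\sigma}$.

In the region $\{\rho\le\sigma^{-1/4}\}$, the map $Y$ is the inclusion of the minimal surface $M$, and the coefficients of $D\cK(0)$ are bounded by $C\sigma\rho^2$. Hence
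\begin{equation}\label{inner}
\cL=-\tfrac\pi2\cL_M+O(\sqrt\sigma)\qquad\text{in }\{\rho\le\sigma^{-1/4}\}.
\end{equation}
In the region $\{r\ge\sigma^{-1/16}\}$ we have $\delta\le C/\ell$. By \eqref{gap}, the linearised mean curvature operator differs there from the Laplacian by a relative error $O(1/\ell)$. Moreover $u_j=jF$ for $r\ge2R$, while for $r\le2R$ both $\sigma r^2/d^2$ and $\sigma r^2/F^2$ are at most $C/\ell$. Let $\eps$ denote the diagonal matrix with entries $\eps_j$. Then \eqref{H_ends} gives
\begin{equation}\label{outer}
\cL=-\tfrac\pi2\,\eps\,\cL_\infty\,\eps+O(1/\ell)\qquad\text{in }\{r\ge\sigma^{-1/16}\}.
\end{equation}

Let $\cG_1$ and $\cG_2$ be the right inverses of the main terms in \eqref{inner} and \eqref{outer}, given by Lemmas \ref{lemma_M} and \ref{lemma_sheets}. We set $\xi_1:=\vartheta(\sigma^{1/8}\rho)$ and $\xi_2:=1-\xi_1$. We choose functions $\tilde\xi_1,\tilde\xi_2$ of $\rho$ which equal $1$ on the supports of $\xi_1,\xi_2$ and are supported in the regions of \eqref{inner} and \eqref{outer} respectively. Both transitions can be spread over intervals of length comparable to $\ell$ in the variable $\log r$. So we may assume that the derivatives of $\tilde\xi_1,\tilde\xi_2$ in this variable are bounded by $C/\ell$. The operator
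$$\cG_0h:=\tilde\xi_1\cG_1(\xi_1h)+\tilde\xi_2\cG_2(\xi_2h)$$
is then uniformly bounded, and $\|\cL\cG_0-I\|\le C/\ell$ on $C^{1/2-\sigma}$. We take $\cG:=\cG_0(\cL\cG_0)^{-1}$.
\end{proof}

\subsubsection{The proof of Proposition \ref{prop_inverse}}

For each $i$ we fix cutoffs $\chi_i',\chi_i''$ in the same patch as $\chi_i$, with $\chi_i'=1$ on the support of $\chi_i$ and $\chi_i''=1$ on the support of $\chi_i'$. Given $h\in C^{1/2}$, we set
$$h_i:=\chi_i'J^\sigma(\chi_ih),\qquad\psi_i:=\cG h_i,\qquad\cQ_0h:=\sum_i\psi_i,$$
where $J^\sigma$ is applied in the coordinates of the $i$-th patch. The functions $h_i$ are $G$-invariant. By \eqref{J1} and Lemma \ref{lemma_local}, $\|\psi_i\|_X\le C\|h\|_{1/2}$.

We have $\chi_i''\cL\psi_i=h_i$. Hence Proposition \ref{prop_expansion}(c) and \eqref{J3} yield, in $C^{1/2}$,
$$\chi_i''D\cN(0)\psi_i=J^{-\sigma}h_i+O(\sqrt\sigma\|h\|_{1/2})=\chi_ih+O(\sqrt\sigma\|h\|_{1/2}).$$
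On the other hand, for any $j$ the cutoff $\zeta=(1-\chi_i'')\chi_j$ satisfies $\zeta\cL\psi_i=0$. By (c) again, $\zeta D\cN(0)\psi_i=O(\sqrt\sigma\|h\|_{1/2})$. Summing over $i$ and $j$, we obtain $\|D\cN(0)\cQ_0-I\|\le C\sqrt\sigma$ on $C^{1/2}$. We conclude by taking $\cQ:=\cQ_0(D\cN(0)\cQ_0)^{-1}$. \qed

\subsection{The expansion of the fractional mean curvature}\label{sec_expansion}

\subsubsection{A singular integral}

Let $\gamma:=3/2-\sigma=s+1/2$. We denote by $\cA$ the Banach algebra of continuous functions $b(x,t,\omega)$ on $\R^2\times[0,1]\times S^1$ which are of class $C^\gamma$ in $(x,t)$, uniformly in $\omega$. For $b\in\cA$ we set
$$\cI_\sigma b(x):=\sigma\int_{S^1}\int_0^1\frac{b(x,t,\omega)-b(x,0,\omega)}{t^{1+s}}\,dt\,d\omega,\qquad\cI_0b(x):=\int_{S^1}\partial_tb(x,0,\omega)\,d\omega.$$
For fixed $s$, the fractional mean curvature is treated in H\"older spaces through similar difference quotients in \cite{CFW}. Here we need estimates which are uniform as $s\to1$. We will repeatedly use that $\sigma\int_0^1t^{-s}dt=1$.

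\begin{lemma}\label{lemma_I}
\begin{enumerate}
\item[(i)] $\|\cI_\sigma b\|_{1/2}\le C\|b\|_\cA$. If $b$ is bounded in $C^3$, then $\|\cI_\sigma b-\cI_0b\|_1\le C\sigma$.
\item[(ii)] Let $b(x,t,\omega)=a(x,t,\omega)\,h(x+\tau t\omega)$, where $\tau\in[0,1]$, $h\in C^\gamma(\R^2)$, and $a$ is bounded together with all its derivatives. Then
$$\|\cI_\sigma b-J^{-\sigma}\cI_0b\|_{1/2}\le C\sigma\|h\|_\gamma,$$
where $C$ only depends on the bounds for $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The supremum bound follows from $|b(x,t,\omega)-b(x,0,\omega)|\le t\|b\|_\cA$. If $x$ is moved by a distance $\lambda\le1$, the numerator in $\cI_\sigma b$ changes by at most
$$C\|b\|_\cA\min\{t\lambda^{\gamma-1},\,\lambda t^{\gamma-1}\}.$$
The H\"older bound follows, because
$$\sigma\lambda^{\gamma-1}\int_0^\lambda t^{-s}dt=\lambda^{1/2},\qquad\sigma\lambda\int_\lambda^1t^{\gamma-2-s}dt\le2\sigma\lambda^{1/2}.$$
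The last statement follows from Taylor's formula in $t$.

(ii) We split the numerator as
$$\big(a(x,t,\omega)-a(x,0,\omega)\big)h(x+\tau t\omega)+a(x,0,\omega)\big(h(x+\tau t\omega)-h(x)\big).$$
The first term, divided by $t$, differs from $\partial_ta(x,0,\omega)h(x)$ by $O(t^{1/2}\|h\|_1)$ in $C^{1/2}$. Its contribution to $\cI_\sigma b$ is therefore equal to its contribution to $\cI_0b$, up to $O(\sigma\|h\|_1)$. By \eqref{J2}, applying $J^{-\sigma}$ to the latter produces an error of the same size.

In the second term we extend the integral to $t\in(0,\infty)$, at the cost of $O(\sigma\|h\|_{1/2})$. We write $\omega=e^{i\alpha}$ and expand $a(x,0,\omega)=\sum_na_n(x)e^{in\alpha}$. The norms $\|a_n\|_2$ decay faster than any power of $|n|$. For real $\eta$,
$$\sigma\int_0^\infty\frac{e^{it\eta}-1}{t^{1+s}}\,dt=-\frac{\Gamma(1+\sigma)}s(-i\eta)^s.$$
Hence the contribution of this term is $\sum_na_n\,p_{n,s}(D)h$, where
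$$p_{n,s}(\xi)=c_{n,s}|\xi|^se^{in\arg\xi},\qquad c_{n,s}:=-\frac{\Gamma(2-s)}s\int_0^{2\pi}(-i\tau\cos\alpha)^se^{in\alpha}\,d\alpha.$$
Its contribution to $\cI_0b$ is given by the same formula with $s=1$. We have $|c_{n,s}-c_{n,1}|\le C\sigma$, uniformly in $n$ and $\tau$. It follows that the symbol
$$p_{n,s}-(1+|\xi|^2)^{-\sigma/2}p_{n,1}=|\xi|^se^{in\arg\xi}\bigg(c_{n,s}-c_{n,1}\Big(\frac{|\xi|^2}{1+|\xi|^2}\Big)^{\sigma/2}\bigg)$$
satisfies \eqref{mult} with $\mu=s$ and $A=C\sigma(1+|n|)^4$. Therefore, in $C^{1/2}$,
$$\sum_na_n\,p_{n,s}(D)h=\sum_na_n\,J^{-\sigma}p_{n,1}(D)h+O(\sigma\|h\|_\gamma).$$
Finally, $p_{n,1}=0$ unless $n=\pm1$, and $p_{\pm1,1}(D)$ are first order differential operators. We conclude by commuting $a_{\pm1}$ with $J^{-\sigma}$, thanks to \eqref{J3}.
\end{proof}

\subsubsection{The proof of Proposition \ref{prop_expansion}}

We fix a cutoff $\zeta$. It is enough to prove (a) and (b) after multiplication by $\zeta$. We choose $c_0\in(0,1/4)$ so small that the coordinate discs of radius $2c_0$ centred in the support of $\zeta$ lie in the patch. We also choose a smooth function $\eta$, equal to $1$ near $0$ and supported in $(-c_0,c_0)$. For $x$ in the support of $\zeta$ we split the integral \eqref{def_N} as
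$$\cN=\cN_1+\cN_2+\cN_3.$$
In $\cN_1$ the integrand is multiplied by $\eta(|y-x|)$, where $y$ lies in the same coordinate chart as $x$. The term $\cN_2$ is present only in the first patch. It is the integral over the two ends which do not contain $x$, with the integrand multiplied by $\eta(|y'-x'|/|x'|)$. The term $\cN_3$ is the remainder.\\

\emph{Step (i): the far part.} On the support of the integrand of $\cN_3$,
$$|Y_\phi(y)-Y_\phi(x)|\ge c\,(\rho(x)+\rho(y)).$$
In the first patch this already holds for the horizontal components, up to an error $O(\|\phi\|_X)$. In the other patches it holds because $M$ is properly embedded and $\phi$ is small. Hence the integrand is bounded by $C(\rho(x)+\rho(y))^{-2-s}$ with respect to the area of $M$. The same is true after one derivative in the patch coordinates of $x$, and after up to two derivatives with respect to $\phi\in X$. Since
\begin{equation}\label{area}
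\int_M(\rho(x)+\rho(y))^{-2-s}\,dA(y)\le C\rho(x)^{-s},
\end{equation}
$\zeta\cN_3$ is a $C^1$ map with values in $C^1$, and
\begin{equation}\label{est_N3}
\|\zeta\cN_3(\phi)\|_1\le C\sigma,\qquad\|\zeta D\cN_3(\phi)\psi\|_1\le C\sigma\|\psi\|_X.
\end{equation}

\emph{Step (ii): the other sheets.} Let $x$ lie on the $i$-th end. On the $j$-th end we have $\nu_\phi\,dA_\phi=\eps_j(-\nabla U_j,1)\,dy'$. We substitute $y'=x'+d\,z$, with $d=d(x')$. The contribution of this end to $\cN_2$ becomes
\begin{equation}\label{sheet}
\eps_j\,\sigma\delta^{-s}\int_{\R^2}\frac{w+e_1+e_2}{\big(|z|^2+(w+e_1)^2\big)^{(3+s)/2}}\,\eta(\delta|z|)\,dz,
\end{equation}
where
$$w:=\frac{U_j(x')-U_i(x')}d,\qquad e_1:=\int_0^1z\cdot\nabla U_j(x'+\tau d\,z)\,d\tau,\qquad e_2:=-z\cdot\nabla U_j(x'+d\,z).$$
We use \eqref{gap} on the set $\delta|z|\le c_0$. The quantities $w$ and $w+e_1$ have the same sign and are bounded away from zero. Moreover, for fixed $z$,
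\begin{equation}\label{we}
|w|+r|\nabla_{x'}w|\le C,\qquad|e_k|+r|\nabla_{x'}e_k|\le C\delta|z|,\quad k=1,2.
\end{equation}
The function $1-\eta(\delta|z|)$ satisfies the same bound as $e_k$, for all $z$. Hence the integrand in \eqref{sheet} differs from $w(|z|^2+w^2)^{-(3+s)/2}$ by $O(\delta|z|(1+|z|)^{-3-s})$, also after applying $r\nabla_{x'}$. This error is integrable in $z$. The integral in \eqref{sheet} is thus equal to
$$\frac{2\pi}{1+s}\,\frac w{|w|^{1+s}}+O(\delta)=\frac\pi w+O(\delta)\qquad\text{in }C^1,$$
where we have used $\sigma\le\delta$. In addition, $\delta^\sigma=1+O(\sigma\ell)=1+O(\delta)$. Therefore \eqref{sheet} equals
$$\frac{\pi\sigma r\,\eps_j}{U_j-U_i}+O(\sigma)\qquad\text{in }C^1.$$

The quantities $w,e_1,e_2$ are affine in $\phi$. Their derivatives in a direction $\psi$ satisfy \eqref{we} with the right-hand sides multiplied by $\delta^{-1}\|\psi\|_X$. So we can differentiate the previous expansion in $\phi$, and each derivative costs a factor $\delta^{-1}\le\sigma^{-1/2}$. Finally, on bounded regions $\cN_2$ and $\cK$ are both $O(\sigma)$, together with their derivatives, so that the factor $\chi_0$ in $\cK$ is harmless. We conclude that, in every patch, $\zeta\cN_2$ is of class $C^1$ and
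\begin{equation}\label{est_N2}
\|\zeta(\cN_2-\cK)(\phi)\|_1\le C\sigma,\qquad\|\zeta D(\cN_2-\cK)(\phi)\psi\|_1\le C\sqrt\sigma\,\|\psi\|_X.
\end{equation}

\emph{Step (iii): the diagonal part.} In the coordinates of the patch we write $y=x+t\omega$ and we set
$$P:=\frac1{\rho(x)}\int_0^1\partial_\omega Y_\phi(x+\tau t\omega)\,d\tau,\qquad n:=\pm\frac{(\partial_1Y_\phi\times\partial_2Y_\phi)(x+t\omega)}{\rho(x)^2},$$
with the sign for which $n$ points along $\nu_\phi$. Then $Y_\phi(y)-Y_\phi(x)=\rho(x)\,tP$, and $P\cdot n=0$ at $t=0$. Therefore
$$\zeta\cN_1(\phi)=\cI_\sigma b_\phi,\qquad b_\phi:=\zeta(x)\,\eta(t)\,\frac{P\cdot n}{|P|^{3+s}}.$$
By \eqref{gap}, the derivatives of $Y$ of any positive order, divided by $\rho$, are bounded uniformly in $\sigma$. If $c_0$ is small, then also $|P|\ge c$. The vector $P$ is affine in $\phi$ and $n$ is quadratic in $\phi$, and both only involve $\phi$ and $\nabla\phi\in C^\gamma$. It follows that $\phi\mapsto b_\phi$ is a smooth map from $\cB$ to $\cA$, with uniformly bounded first and second derivatives. By Lemma \ref{lemma_I}(i), $\zeta\cN_1$ is smooth with values in $C^{1/2}$, and
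\begin{equation}\label{est_N1a}
\|\zeta(D\cN_1(\phi)-D\cN_1(0))\psi\|_{1/2}\le C\|\phi\|_X\|\psi\|_X.
\end{equation}

Let $\tilde b_\phi$ be defined like $b_\phi$, with the exponent $3+s$ replaced by $4$. Let $\mathrm I$ be the first fundamental form of $Y_\phi$ at $x$, and let $\mathrm{II}:=\nabla^2Y_\phi\cdot\nu_\phi$. Differentiating the identity $\partial_\omega Y_\phi\cdot(\partial_1Y_\phi\times\partial_2Y_\phi)=0$, we find
$$\partial_t(P\cdot n)|_{t=0}=-\tfrac12\rho^{-3}\sqrt{\det\mathrm I}\ \mathrm{II}(\omega,\omega).$$
The angular measure of the metric $\mathrm I$ is $\sqrt{\det\mathrm I}\,d\omega/\mathrm I(\omega,\omega)$. Hence, for any $\phi\in\cB$,
\begin{equation}\label{classical}
\cI_0\tilde b_\phi=-\frac{\zeta\rho}2\int_{S^1}\frac{\mathrm{II}(\omega,\omega)\sqrt{\det\mathrm I}}{\mathrm I(\omega,\omega)^2}\,d\omega=\frac\pi2\,\zeta\rho\,H[Y_\phi].
\end{equation}
For $\phi=0$, the function $\tilde b_\phi$ is bounded in every $C^k$, and $b_\phi-\tilde b_\phi=O(\sigma)$ in every $C^k$. By Lemma \ref{lemma_I}(i) and \eqref{classical},
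\begin{equation}\label{est_N1b}
\|\zeta\big(\cN_1(0)-(\cH-\cK)(0)\big)\|_{1/2}\le C\sigma.
\end{equation}

The derivative of $\tilde b_\phi$ at $\phi=0$ in the direction $\psi$ is a finite sum of terms as in Lemma \ref{lemma_I}(ii). Those coming from $n$ have $\tau=1$, and those coming from $P$ are integrated over $\tau\in[0,1]$. In each of them $h$ is a component of $\rho^{-1}\nabla(\rho\psi N)$, multiplied by a cutoff, so that $\|h\|_\gamma\le C\|\psi\|_X$. The derivative of $b_\phi$ differs from that of $\tilde b_\phi$ by $O(\sigma\|\psi\|_X)$ in $\cA$. We apply Lemma \ref{lemma_I} and differentiate \eqref{classical} in $\phi$. This gives
\begin{equation}\label{est_N1c}
\big\|\zeta D\cN_1(0)\psi-J^{-\sigma}\big(\zeta(\cL-D\cK(0))\psi\big)\big\|_{1/2}\le C\sigma\|\psi\|_X.
\end{equation}

\emph{Step (iv): conclusion.} Statement (a) follows from \eqref{est_N3}, \eqref{est_N2} and \eqref{est_N1b}. Statement (b) follows from \eqref{DK}, \eqref{est_N3}, \eqref{est_N2} and \eqref{est_N1a}. By \eqref{DK} and \eqref{J2},
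$$\|(J^{-\sigma}-I)(\zeta D\cK(0)\psi)\|_{1/2}\le C\sigma\|\psi\|_X.$$
Together with \eqref{est_N3}, \eqref{est_N2} and \eqref{est_N1c}, this proves (c). \qed

\subsection{The cone at infinity}\label{sec_cone}

It remains to compute the limit in Theorem \ref{main_th}(ii). We do so by a uniqueness argument for the blow-downs of $\Sigma_s$.

Let $M^*$ be the disjoint union of three copies of $\R^2\setminus\{0\}$. We regard it as a single patch with the coordinates $(\log r,\theta)\in\R\times S^1$, and we set
$$\rho:=r,\qquad u_j:=j\sqrt\sigma\,r,\qquad d:=\sqrt\sigma\,r,\qquad\chi_0:=1.$$
We define $X^*,\cB^*,\cN^*,\cL^*$ on $M^*$ as before. The only difference is that we now require invariance just under the rotation by $2\pi/(g+1)$, which still excludes the frequencies $\pm1$. The bounds \eqref{gap} and \eqref{area} hold on $M^*$. So the proof of Proposition \ref{prop_expansion} applies without change, and gives (b) and (c) for $\cN^*$ with $\zeta=1$.

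By \eqref{H_ends},
$$\cL^*\psi=-\tfrac\pi2\,\eps\,r\,(\Delta+r^{-2}\mathsf A)(r\,\eps\,\psi)+O(\sigma\|\psi\|_{X^*}).$$
The main term decouples into the operators $e^{-t}(\partial_t^2+\partial_\theta^2+\kappa)e^t$, with $t=\log r$ and $\kappa\in\{0,1,6\}$. For each admissible frequency $m$, the roots $\pm\sqrt{m^2-\kappa}$ have real part different from $\pm1$. Hence no nonzero invariant solution to $(\partial_t^2+\partial_\theta^2+\kappa)u=0$ is bounded on the whole cylinder by a multiple of $e^t$, or by a multiple of $e^{-t}$. By Proposition \ref{prop_fredholm} these operators are isomorphisms. Consequently $\|\psi\|_{X^*}\le C\|\cL^*\psi\|_{1/2-\sigma}$. By \eqref{J1} and (c),
$$\|\psi\|_{X^*}\le C\|J^{-\sigma}\cL^*\psi\|_{1/2}\le C\|D\cN^*(0)\psi\|_{1/2}+C\sqrt\sigma\,\|\psi\|_{X^*}.$$
The last term can be absorbed. Together with (b), this shows that $\cN^*$ is injective on the convex set $\cB^*$ when $\sigma$ is small.

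We now fix such a $\sigma$ and the solution $\phi$ given by \eqref{size}. Let $\lambda_k\to\infty$. By \eqref{size} and Lemma \ref{lemma_profile}, along a subsequence,
$$\lambda_k^{-1}U_j(\lambda_kx')\to j\sqrt\sigma\,r+\eps_j\,r\,\phi_j^*(x')\qquad\text{in }C^2_{loc}(\R^2\setminus\{0\}),$$
for some $\phi^*\in\cB^*$. The surfaces $\lambda_k^{-1}\Sigma_s$ are $s$-minimal, and we can pass to the limit in the corresponding surface integrals at any point with $r>0$. Indeed, near the diagonal the integrands are bounded by a multiple of $|y-x|^{-1-s}$. The tails are uniformly small by the quadratic area growth. The part of $\lambda_k^{-1}\Sigma_s$ in $\{r\le\varrho\}$ has area at most $C\varrho^2$ for large $k$. Hence $\cN^*(\phi^*)=0$.

By injectivity, $\phi^*$ is the only zero of $\cN^*$ in $\cB^*$. In particular it does not depend on the sequence $\lambda_k$. The set of zeros in $\cB^*$ is preserved by dilations, by all rotations about the vertical axis, and by the reflection $x_3\mapsto-x_3$, which exchanges the two outer sheets. Therefore $\phi^*$ is invariant under all these transformations. This means that the limit sheets are the graphs of $j\,a_s\,r$, for some constant $a_s$. Since $\phi^*\in\cB^*$, we have $|a_s-\sqrt\sigma|\le\sqrt\sigma\,\ell^{-1/4}$. This completes the proof of Theorem \ref{main_th}. \qed

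\end{document}
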